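# Stochastic degenerate parabolic equations in infinite volume: the Hwa–Kardar exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long-time behavior on $\mathbb R^N$, $N\ge2$, of the Burgers equation with transverse diffusion and homogeneous additive noise. The longitudinal viscosity may vanish, and the noise need not be small or conserve mass. For every mean we construct a stationary solution, prove its uniqueness and obtain a polynomial rate of synchronization. In dimensions two and three we prove that the scaling exponents are those predicted by Hwa and Kardar in 1989, with upper and lower bounds that match up to constants. We also show that the solution and the noise have no jointly Gaussian scaling limit.

## 1. Introduction

This paper concerns the large-scale behavior of the equation

$$
du+\partial_1\Big(\frac{u^2}{2}\Big)dt=(\Delta_y+\nu\Delta)u\,dt+dW,\qquad x=(x_1,y)\in\mathbb R\times\mathbb R^{N-1},\tag{1.1}
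$$

where $\nu\in[0,1]$ and the noise is white in time, smooth and homogeneous in space. For $\nu=0$ it is the stochastic version of the model equation with partial diffusivity studied in [14]. Hwa and Kardar [15] introduced (1.1) as a continuum description of a running sandpile and of self-organized criticality. For $N=2$ it was later proposed as a reduced model of flocks [19].

Hwa and Kardar predicted that, below four dimensions, (1.1) has a scale-invariant stationary state with dynamic, roughness and anisotropy exponents

$$
z=\frac6{7-N},\qquad \chi=\frac{1-N}{7-N},\qquad \zeta=\frac3{7-N}.\tag{1.2}
$$

Thus, in the plane, a disturbance should spread over a distance $t^{5/6}$ in time $t$, and the stationary field should fluctuate by $t^{-1/6}$ on that scale. Even the existence of this state is a nonlinear effect. Without the flux, the variance in the plane grows like $\log t$ if $\nu>0$ and like $\sqrt t$ if $\nu=0$. Our aim is to prove these predictions.

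On a torus, (1.1) is covered by the well-posedness theory of Debussche, Hofmanová and Vovelle [6], which is our starting point. Invariant measures of periodic conservation laws were obtained by E, Khanin, Mazel and Sinai [13] and by Debussche and Vovelle [7], by methods that depend on the compactness of the domain. On the line, stationary solutions are known when the force is the derivative of a stationary potential [1, 2, 10, 12, 16]. Dunlap [11] proved existence for the vector Burgers equation with such a force in two and three dimensions.

For conservative noise, exact large-scale results are available when white noise is invariant. The KPZ exponent in dimension one was found in [3], and the scaling limits in higher dimensions are Gaussian [4, 5]. Equation (1.1) has no known explicit invariant measure and no Cole–Hopf or Lax–Oleinik formula, and for $N<4$ its nonlinearity is not a perturbation at large scales. We know of no earlier proof of the existence of its stationary state or of (1.2).

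The closest antecedents of our method are the works of Dembin, Elboim, Hadas and Peled [8], Otto, Palmieri and Wagner [17], and Dembin, Elboim and Peled [9] on lattice minimizers in a random potential. From them we take the combination of shear invariance, Gaussian concentration and a dyadic decomposition, closed by a self-improving estimate. We also take the use of order preservation to handle random endpoints. The $L^1$-contraction on the probability space is used as in [12]. The comparison of speeds in Section 5 is modeled on arguments for second-class particles, as in [3].

Three further ingredients are needed here.

1. The characteristics of (1.1) move transversally as an independent Brownian motion. Averaging over it weakens the effect of the noise by exactly the factor that produces (1.2) (Proposition 4.1).
2. A martingale argument transfers this bound from averaged to individual characteristics without loss (Proposition 4.3).
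3. An exact identity links the characteristics to the conditional expectation of the solution given the past (Proposition 4.4). It gives the lower bound on spreading and excludes Gaussian limits.

Section 2 states the results. Section 3 contains the comparison principles and Section 4 the uniform estimates. The stationary solutions are constructed in Section 5 and the exponents are identified in Section 6. The Appendix passes from the torus to the whole space.

## 2. Hypotheses and the main results

### 2.1. Hypotheses

Let $N\ge2$ and $\mathcal L=\Delta_y+\nu\Delta$. The equation with any nonzero coupling constant, any positive transverse diffusivity and any nonnegative longitudinal diffusivity reduces to (1.1) by rescaling.

Let $\xi$ be a space-time white noise on $\mathbb R\times\mathbb R^N$, and let $\mathcal F_t$ be generated by its restriction to times before $t$. We fix $\rho\in C_c^\infty(\mathbb R^N)$ and set
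$$W(t,x)=\int_0^t\!\int\rho(x-z)\,\xi(ds,dz).$$
Almost surely all spatial derivatives of $W$ are continuous and

$$
\sup_{|t|\le T,\,|x|\le L}|\partial_x^jW|=o(\log L)\quad\text{as }L\to\infty,\quad\text{for all }T,j.\tag{2.1}
$$

We put $\alpha=(N-1)/6$ if $N\in\{2,3\}$. If $N\ge4$, then $\alpha$ is any fixed number in $(0,1/2)$. In all cases
$$3\alpha\le\frac{N-1}2,\qquad \beta:=1-\alpha>\frac12 .$$
Outside the Appendix, a constant $C$ never depends on $\nu$ or on time variables. It may depend on $N,\rho,\alpha$ and on the parameters $p,\varepsilon,\kappa,\psi$ of the statement at hand. We write $a\asymp b$ if $b/C\le a\le Cb$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

### 2.2. Definitions

Random fields on $\mathbb R^N$ are *homogeneous* if their joint law with $\xi$ is invariant under spatial translations. For several fields this is always meant jointly. We write $\|\cdot\|_p$ for the $L^p$-norm of a random variable, and
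$$\|v\|_p^p=\mathbb E\int_{[0,1]^N}|v|^p\,dx$$
for a homogeneous field. If $v$ is continuous, then $\|v\|_p=\|v(x)\|_p$ for every $x$. Limits of continuous homogeneous fields therefore have well-defined values $v(x)\in L^p(\Omega)$. Norms of deterministic functions are denoted by $|\cdot|_{L^p}$.

A *datum at time $s$* is a homogeneous field $u_0$, independent of the noise after time $s$, with $\|u_0\|_1<\infty$. It is *smooth* if it and each of its derivatives are bounded by deterministic constants. By truncation and convolution, smooth data are dense.

A function of $(t,x)$ is *tame* if it and all its spatial derivatives are continuous and $O(\langle x\rangle^\varepsilon)$ for every $\varepsilon>0$, locally uniformly in $t$.

**Proposition 2.1.**

(i) *Let $\nu>0$. For every path $W$ satisfying (2.1) and every $u_0\in C_b^\infty$, equation (1.1) has a unique tame solution with $u(s)=u_0$. For the random noise and a smooth datum, the variable*
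$$K=\sup_{s\le t\le T,\ x}\langle x\rangle^{-1/2}|u(t,x)|\tag{2.2}$$
*has finite moments of all orders.*

(ii) *For a smooth datum and each $t$, these solutions converge in $\|\cdot\|_1$ as $\nu\to0$. The limit is also the infinite-volume limit of the periodic kinetic solutions of [6]. We call it the solution for $\nu=0$.*

The proof is in the Appendix. By Lemma 3.1 below, two such solutions, both started at or before time $s$, satisfy
$$\|u(t)-v(t)\|_1\le\|u(s)-v(s)\|_1,\qquad t\ge s.\tag{2.3}$$
Hence the solution map extends by density to a contraction $S_{s,t}$ on all data, and $S_{r,t}S_{s,r}=S_{s,t}$.

**Definition 2.2.** A *stationary solution* is a family $(U(t))_{t\in\mathbb R}$ whose law is invariant under time shifts, such that $U(s)$ is a datum at time $s$ and $S_{s,t}U(s)=U(t)$ for $s\le t$. If $U(0,0)\in L^2(\mathcal F_0)$, its *response function* is the element $\Gamma\in L^2(\mathbb R_+\times\mathbb R^N)$ defined by
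$$\mathbb E[U(0,0)\,\xi(\varphi)]=\int_0^\infty\!\!\int\Gamma(r,x)\,\varphi(-r,x)\,dx\,dr,\qquad\varphi\in L^2(\mathbb R\times\mathbb R^N).$$

Thus $\Gamma(r,x)$ is the mean effect at $(0,0)$ of an infinitesimal impulse of $\xi$ at $(-r,x)$.

### 2.3. The main results

**Theorem 2.3 (Stationary solutions).** *Let $N\ge2$, $\nu\in[0,1]$ and $c\in\mathbb R$.*

(i) *The limit $U^c(t)=\lim_{T\to\infty}S_{t-T,t}c$ exists in $\|\cdot\|_p$ for all $p<\infty$. It is an adapted stationary solution with mean $c$, and $\|U^c(t)-c\|_p\le C$. For all $\varepsilon>0$ and $T\ge1$,*
$$\|S_{t-T,t}c-U^c(t)\|_1\le CT^{-\alpha+\varepsilon}.\tag{2.4}$$

(ii) *Let $u_0$ be a datum independent of $\xi$ such that*
$$\lim_{\ell\to\infty}\Big\|\frac1\ell\int_0^\ell u_0(\cdot+\lambda e_1)\,d\lambda-c\Big\|_1=0.\tag{2.5}$$
*Then $\|S_{0,t}u_0-U^c(t)\|_1\to0$ as $t\to\infty$. In particular, the law of $U^c(0)$ is the only homogeneous integrable invariant law satisfying (2.5).*

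Write $U=U^0$, and for $N\in\{2,3\}$ define
$$U_T(x)=T^\alpha U(0,T^\beta x_1,T^{1/2}y),\qquad \xi_T(t,x)=T^{1+\alpha}\xi(Tt,T^\beta x_1,T^{1/2}y).$$
Since $\beta+\frac{N-1}2=1+2\alpha$ in these dimensions, $\xi_T$ is again a white noise.

**Theorem 2.4 (Exponents).** *Let $N\in\{2,3\}$, $\nu\in[0,1]$, $\rho\ge0$ and $m=\int\rho>0$. Let $1\le p<\infty$.*

(i) *For almost every $r\ge1$, the function $\Gamma(r,\cdot)$ is nonnegative, has integral $m$, and*
$$\int|x_1|^p\,\Gamma(r,x)\,dx\asymp r^{p(7-N)/6},\qquad\int|y|^p\,\Gamma(r,x)\,dx\asymp r^{p/2}.$$

(ii) *For $T\ge1$,*
$$\big\|\mathbb E[U(0)\mid\mathcal F_{-T}]\big\|_p\asymp T^{-(N-1)/6}.$$
*Moreover $\|S_{-T,0}0-U(0)\|_1\ge T^{-\alpha}/C$, so the exponent $\alpha$ in (2.4) is optimal.*

(iii) *For every nonzero $\psi\in C_c^\infty(\mathbb R^N)$, one has $\|\langle U_T,\psi\rangle\|_2\asymp1$ for all large $T$.*

(iv) *The laws of the random distributions $(U_T,\xi_T)$, $T\ge1$, are tight, and no limit point as $T\to\infty$ is Gaussian.*

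These statements give $z=1/\beta$, $\chi=-\alpha/\beta$ and $\zeta=1/(2\beta)$, which is (1.2).

**Remark 2.5.** For $N\ge4$ the proof gives $\int|x_1|^p\Gamma(r,x)\,dx\le Cr^{p/2+\varepsilon}$, so power-law superdiffusion ends at dimension four. We do not prove that the limit point in (iv) is unique. The proofs use the quadratic flux and the linear diffusion, and do not cover the general coefficients of [6].

## 3. Comparison principles

We assume $\nu>0$ from here to the end of Section 5.1.

### 3.1. Characteristics

Let $B=(B^1,B')$ be a Brownian motion with generator $\mathcal L$ on an auxiliary space, with law $\mathbf P$ and expectation $\mathbf E$. For variables that depend on $B$, the norm $\|\cdot\|_p$ refers to $\mathbb P\otimes\mathbf P$.

Let $a$ be tame, possibly apart from finitely many jumps in time. The backward characteristic from $(t,x)$ is
$$X_r=x+B_r+D_re_1,\qquad D_r=-\int_0^ra(t-q,X_q)\,dq .$$
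We write $X_r^a(t,x)$ and $D_r^a(t,x)$ when necessary, and set $Z_r=\mathbf ED_r$.

If $|a|\le K\langle x\rangle^{1/2}$, then
$$\sup_{q\le r}\langle X_q\rangle\le C\big(\langle x\rangle+K^2r^2+\sup_{q\le r}|B_q|\big).\tag{3.1}$$
For fixed $B$ and $y$, the map $\Phi:x_1\mapsto X_r^1$ is an increasing diffeomorphism of $\mathbb R$, with derivative
$$J_r=\exp\Big(-\int_0^r\partial_1a(t-q,X_q)\,dq\Big).$$
Also, $a\le\tilde a$ implies $D^a\ge D^{\tilde a}$.

If $a$ and $f\ge0$ are homogeneous, then for every fixed path $B$,
$$\mathbb E\big[f(X_r(t,x))J_r(t,x)\big]=\mathbb Ef(0).\tag{3.2}$$
Indeed, the left side does not depend on $x$. Put $y'=y+B'_r$, integrate over $x_1\in[0,1]$ and change variables. Homogeneity gives
$$\int\mathbb E\big[f(\lambda,y')\mathbf 1_{\Phi^{-1}(\lambda)\in[0,1]}\big]d\lambda=\int\mathbb E\big[f(0,y')\mathbf 1_{\lambda+\Phi^{-1}(0)\in[0,1]}\big]d\lambda=\mathbb Ef(0).$$

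**Lemma 3.1.** *Let $u,v$ be tame solutions on $[t-r,t]$ with the same $W$. Put $w=u-v$ and $a=(u+v)/2$. Let $\Sigma$ be the event that $w(t-q,X_q^a(t,x))>0$ for all $q\le r$. Then*
$$w^+(t,x)=\mathbf E\big[w^+(t-r,X_r^a)\,J_r\,\mathbf 1_\Sigma\big].\tag{3.3}$$
*Consequently tame solutions are unique, preserve order and satisfy (2.3).*

*Proof.* We have $\partial_tw+\partial_1(aw)=\mathcal Lw$. By Itô's formula, $w(t-q,X_q^a)J_q$ is a continuous local martingale under $\mathbf P$. Its supremum is integrable by (3.1) and tameness. Stopping it at its first zero gives (3.3). Uniqueness and order preservation follow at once. Inequality (2.3) follows from (3.2), and passes to the limit $\nu=0$. ∎

### 3.2. Heights

Until the end of Section 4, $u$ starts at time $0$ and its datum satisfies the following hypothesis.

**(H)** $u_0$ is a smooth datum independent of $\xi$, and there is a constant $\kappa\ge0$ such that $\big|\int_I u_0(\lambda,y)\,d\lambda\big|\le\kappa\min(1,|I|)$ for all intervals $I$ and all $y$.

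We set $\mathcal G_s=\sigma(u_0)\vee\mathcal F_s$ and extend $u$ by zero to negative times, so that
$$(\partial_s-\mathcal L)u+\partial_1(u^2/2)=\mathbf 1_{s>0}\dot W+u_0\,\delta_{s=0}.\tag{3.4}$$

A *potential* is a finite sum $\Psi=\Psi_0(s,x)\,ds+\sum_i\psi_i(x)\delta_{s_i}$ that vanishes for very negative $s$. The functions $\Psi_0,\psi_i$ are required to be smooth with bounded spatial derivatives.

Let $\tilde u$ be a piecewise tame solution, vanishing for very negative times, of (3.4) with $\partial_1\Psi$ added to the right side. The *height* of $\tilde u$ relative to $u$ is the solution $g$, given by Duhamel's formula, of
$$(\partial_s-\mathcal L)g=\Psi-\tfrac12(\tilde u^2-u^2).$$
Uniqueness for the heat equation among functions of polynomial growth gives $\partial_1g=\tilde u-u$. The same definition applies when $u$ has itself been perturbed by a potential. Relative heights are then additive.

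**Lemma 3.2.** *For any such pair $u,\tilde u$, and any $t$ different from the $s_i$,*
$$\mathbf E\int_{s<t}\Psi\big(ds,X^{\tilde u}_{t-s}(t,x)\big)\le g(t,x)\le\mathbf E\int_{s<t}\Psi\big(ds,X^{u}_{t-s}(t,x)\big).\tag{3.5}$$
*If $\Psi$ ranges over a finite-dimensional space, then $g(t,x)$ is concave in $\Psi$, with supergradient $\Psi'\mapsto\mathbf E\int_{s<t}\Psi'(ds,X^{\tilde u}_{t-s}(t,x))$.*

*Proof.* The equation for $g$ can be written in the two forms
$$(\partial_s+u\partial_1-\mathcal L)g=\Psi-\tfrac12(\partial_1g)^2,\qquad(\partial_s+\tilde u\partial_1-\mathcal L)g=\Psi+\tfrac12(\partial_1g)^2 .$$
Apply Itô's formula along $X^u$ and $X^{\tilde u}$, respectively, and discard the squares. The stochastic integrals are martingales by (3.1), since the derivatives of $g$ grow polynomially. This proves (3.5).

By additivity and the upper bound, $\Psi\mapsto g(t,x)$ has at every point a touching affine majorant with the stated slope. This proves the last assertion. ∎

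### 3.3. Galilean transformations

Fix $t>0$. Let $\gamma$ be continuous and piecewise affine on $(-\infty,t]$, with $\gamma(s)=0$ for $s\le t_0$. Let $u^\gamma$ be the solution perturbed by the potential $x_1\ddot\gamma(ds)$, and let $g^\gamma$ be its height relative to $u$. In other words, a constant is added to the solution at each corner of $\gamma$.

The function $u^\gamma(s,x+\gamma(s)e_1)-\dot\gamma(s)$ solves (3.4) with datum $u_0(\cdot+\gamma(0)e_1)$ and white noise $\xi(s,x+\gamma(s)e_1)$. The corresponding path is
$$W(s,x+\gamma(s)e_1)-\int_0^s\dot\gamma(q)\,\partial_1W(q,x+\gamma(q)e_1)\,dq .$$
It satisfies (2.1), so this transformation also constructs $u^\gamma$ pathwise.

The transformed datum and noise have the same joint law as $(u_0,\xi)$. Hence
$$D_r^{u^\gamma}(t,0)\overset{\rm law}=D_r^u(t,0)+\gamma(t-r)-\gamma(t),\quad\text{and likewise for }Z_r.\tag{3.6}$$

**Lemma 3.3.** *With $\bar u=\mathbb E[u\mid\mathcal G_{t_0}]$,*
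$$\Big|\mathbb E[g^\gamma(t,0)\mid\mathcal G_{t_0}]+\frac12\int_{t_0}^t\dot\gamma^2ds+\int_{-\gamma(t)}^0\bar u(t,\lambda e_1)\,d\lambda\Big|\le\kappa\min(1,|\gamma(0)|).$$

*Proof.* Put $\sigma(x)=-\int_{x_1-\gamma(0)}^{x_1}u_0(\lambda,y)\,d\lambda$. Let $u^\sharp$ be obtained from $u^\gamma$ by adding the potential $\sigma\delta_0$, and let $g^\sharp$ be its height relative to $u$. By (3.5) and (H),
$$|g^\sharp-g^\gamma|\le\kappa\min(1,|\gamma(0)|).$$

The datum of $u^\sharp$ is $u_0(\cdot-\gamma(0)e_1)$, so its Galilean transform has datum $u_0$. The transformed noise agrees with $\xi$ before $t_0$. Thus, given $\mathcal G_{t_0}$, the field $u^\sharp$ has the law of $u_\gamma+\dot\gamma$, where we write $f_\gamma(s,x)=f(s,x-\gamma(s)e_1)$.

Let $\bar q=\mathbb E[u^2/2\mid\mathcal G_{t_0}]$. By (2.2), the conditional expectations below are piecewise continuous and grow polynomially. We obtain
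$$(\partial_s-\mathcal L)\,\mathbb E[g^\sharp\mid\mathcal G_{t_0}]=x_1\ddot\gamma+\sigma\delta_0+\bar q-\bar q_\gamma-\dot\gamma\,\bar u_\gamma-\tfrac12\dot\gamma^2 .$$
For $s>t_0$ we also have $(\partial_s-\mathcal L)\bar u=-\partial_1\bar q+u_0\delta_0$. Differentiation then shows that
$$\dot\gamma(s)x_1-\frac12\int_{-\infty}^s\dot\gamma^2-\int_{x_1-\gamma(s)}^{x_1}\bar u(s,\lambda,y)\,d\lambda$$
solves the same equation as $\mathbb E[g^\sharp\mid\mathcal G_{t_0}]$. Both functions vanish before $t_0$, so they coincide. Evaluate them at $(t,0)$. ∎

### 3.4. Perturbations of the noise

Let $I=(\max(t_0,0),t)$. For $\varphi\in C_c^\infty(I\times\mathbb R^N)$, replacing $\xi$ by $\xi+\varphi$ amounts to adding the potential
$$\Psi_\varphi(s,x)=\int_{-\infty}^{x_1}(\rho*\varphi)(s,\lambda,y)\,d\lambda .$$

Let $F$ be a function of $u_0$ and of the noise on $(0,t)$. We say that $F$ has *gradient* $k$, a random element of $L^2(I\times\mathbb R^N)$, if the following holds on every finite-dimensional space of such $\varphi$. Almost surely, $\varphi\mapsto F(\xi+\varphi)$ is locally Lipschitz, with differential $\langle k(\xi+\varphi),\cdot\rangle$ almost everywhere.

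**Lemma 3.4.** *If $p\ge2$ and $F,|k|_{L^2}\in L^p(\Omega)$, then*
$$\|F-\mathbb E[F\mid\mathcal G_{t_0}]\|_p\le C_p\big\||k|_{L^2}\big\|_p,\qquad\mathbb E[F\,\xi(\varphi)]=\mathbb E\langle k,\varphi\rangle .$$

*Proof.* For the standard Gaussian measure on $\mathbb R^n$ and locally Lipschitz $f$, one has $\|f-\mathbb Ef\|_p\le C_p\|\,|\nabla f|\,\|_p$, with $C_p$ independent of $n$ [18].

Choose an orthonormal basis of $L^2(I\times\mathbb R^N)$ consisting of test functions. Apply this inequality to the first $n$ coordinates of $\xi$, with everything else fixed. Then let $n\to\infty$, using the backward martingale theorem and the zero-one law. The second assertion is Gaussian integration by parts in one coordinate. ∎

## 4. Uniform estimates

Unless indicated otherwise, $D_r$ and $Z_r$ refer to the characteristic of $u$ from $(t,0)$.

### 4.1. Averaged characteristics

**Proposition 4.1.** *Under (H), for all $p<\infty$ and $t,r>0$,*
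$$\|Z_r\|_p\le Cr(1+r)^{-\alpha},\qquad\|u(t)\|_p\le C .$$

*Proof.* We may assume $p\ge2$. Fix $t$ and put
$$M=1+\sup_{r>0}\frac{\|Z_r\|_p}{r(1+r)^{-\alpha}} .$$
By (2.2) and (3.1), $|D_r|$ is bounded by $\min(r,t)$ times a variable with finite moments that does not depend on $r$. Hence $M<\infty$. We will show that $M\le C\sqrt M$.

*Step 1: second differences.* For $\tau>0$ let $Q_\tau=Z_{2\tau}-2Z_\tau$. Let $\gamma$ vanish before $t_0=t-2\tau$, with slope $b$ on $(t-2\tau,t-\tau)$ and slope $-b$ on $(t-\tau,t)$. Set $F(b)=g^\gamma(t,0)$.

The potential is $bx_1(\delta_{t-2\tau}-2\delta_{t-\tau})$. So (3.5) shows that $F(b)\in L^p$ and $F(b)\le bQ_\tau$. Using both signs of $b$,
$$|Q_\tau|\le\frac{|F(b)|+|F(-b)|}{|b|}.\tag{4.1}$$
Since $\gamma(t)=0$, Lemma 3.3 gives
$$\big|\mathbb E[F(b)\mid\mathcal G_{t_0}]\big|\le b^2\tau+\kappa\min(1,|b|t)\mathbf 1_{t<2\tau}.\tag{4.2}$$

*Step 2: the gradient of $F(b)$.* By additivity, the change of $F(b)$ under $\xi\to\xi+\varphi$ is a difference of two heights. One is the height of $u^\gamma[\xi+\varphi]$ relative to $u^\gamma[\xi]$, and the other is the height of $u[\xi+\varphi]$ relative to $u[\xi]$. Both are concave in $\varphi$. By Lemma 3.2, $F(b)$ has gradient
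$$k(t-r,x)=\mathbf E\int_{D_r}^{D_r^{u^\gamma}}\rho(B_r+\lambda e_1-x)\,d\lambda .$$

Put $d_r=\mathbf E|D_r^{u^\gamma}-D_r|$. The $L^1$ and $L^\infty$ norms of $k(t-r,\cdot)$ are at most $Cd_r$. Since $\rho$ has compact support, we also have
$$|k(t-r,x)|\le C\,\mathbf P(|B_r'-y|\le C)\le C(1+r)^{-(N-1)/2}\le C(1+r)^{-3\alpha}.$$
Lemma 3.4 and Minkowski's inequality therefore give
$$\big\|F(b)-\mathbb E[F(b)\mid\mathcal G_{t_0}]\big\|_p^2\le C\int_0^{2\tau}\|d_r\|_p\min\big\{\|d_r\|_p,\,(1+r)^{-3\alpha}\big\}\,dr.\tag{4.3}$$

*Step 3: the bound on $d_r$.* Let $\gamma^*$ vanish before $t_0$ and satisfy $\ddot\gamma^*=|\ddot\gamma|$. Order preservation gives $u^{\gamma^*}\ge\max(u,u^\gamma)$. Hence
$$|D_r^{u^\gamma}-D_r|\le D_r^{u^\gamma}+D_r-2D_r^{u^{\gamma^*}} .$$
Apply $\mathbf E$ and use (3.6) for each term. This yields
$$\|d_r\|_p\le4\|Z_r\|_p+7|b|r\le4Mr(1+r)^{-\alpha}+7|b|r .$$

*Step 4: conclusion.* If $\tau\ge1$, take $|b|=\tau^{-\alpha}$. Then $\|d_r\|_p\le CM(1+r)^{1-\alpha}$ for $r\le2\tau$. As $\alpha<1/2$, the right side of (4.3) is at most $CM\tau^{2-4\alpha}$. By (4.1) and (4.2),
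$$\|Q_\tau\|_p/\tau\le C\sqrt M\,\tau^{-\alpha}.$$

If $\tau<1$, take $|b|=\sqrt M\tau^{1/4}$. Then $\|d_r\|_p\le CMr$, and the right side of (4.3) is at most $CM^2\tau^3$. Hence
$$\|Q_\tau\|_p/\tau\le C\sqrt M\,\tau^{1/4}+C\,\frac t\tau\,\mathbf 1_{t<2\tau}.$$

Since $Z_r$ is constant for $r\ge t$,
$$\frac{Z_r}r=-\sum_{j\ge0}\frac{Q_{2^jr}}{2^{j+1}r}.$$
Summing the geometric series gives $\|Z_r\|_p\le C\sqrt M\,r(1+r)^{-\alpha}$. Thus $M\le C\sqrt M$, and $M\le C$.

Finally, $u(t,0)=-\lim_{r\to0}Z_r/r$, so Fatou's lemma gives the second estimate. ∎

### 4.2. Individual characteristics

The next lemma evaluates a monotone random map at a point that may depend on the map.

**Lemma 4.2.** *Let $\Theta$ be a continuous random function on $\mathbb R$. Assume that $\lambda+\Theta(\lambda)$ is nondecreasing and that the law of $\Theta(\lambda)$ does not depend on $\lambda$. Then for every real random variable $Y$, every $\theta\in(0,1)$ and every $p\ge1$,*
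$$\|\Theta(Y)\|_p\le\theta\|Y\|_p+16\,\theta^{-1/p}\|\Theta(0)\|_p .$$

*Proof.* Suppose that $a:=|\Theta(Y)|>\theta|Y|$. By monotonicity, $|\Theta|\ge a/2$ on one of the two intervals of length $a/2$ with endpoint $Y$. On that interval $|\lambda|\le2a/\theta\le4|\Theta(\lambda)|/\theta$. Thus
$$(a/2)^p\le\int|\Theta(\lambda)|^{p-1}\mathbf 1_{|\lambda|\le4|\Theta(\lambda)|/\theta}\,d\lambda .$$
The right side has expectation $8\theta^{-1}\|\Theta(0)\|_p^p$, and the claim follows. ∎

**Proposition 4.3.** *Under (H), $\|D_r\|_p\le Cr^\beta$ for all $p<\infty$ and $t,r>0$.*

*Proof.* It suffices to treat $p\ge2$ so large that $\frac12+\frac1{2p}<\beta$. Fix $T$ and put
$$M=\sup_{t\le T,\ r>0}r^{-\beta}\|D_r(t,0)\|_p .$$
This is finite, as in the preceding proof.

Fix $t\le T$, $\tau>0$ and an integer $n$. Let $\Theta_j(\lambda)$ be the displacement $D_\tau(t-j\tau,B_{j\tau}+\lambda e_1)$, computed with the Brownian motion $B_{j\tau+\cdot}-B_{j\tau}$. Let $\bar\Theta_j(\lambda)=Z_\tau(t-j\tau,B_{j\tau}+\lambda e_1)$.

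The increment $D_{(j+1)\tau}-D_{j\tau}$ equals $\Theta_j(D_{j\tau})$. Its conditional mean given $u_0$, $\xi$ and $B|_{[0,j\tau]}$ is $\bar\Theta_j(D_{j\tau})$. With $R=\max_{j\le n}\|D_{j\tau}\|_p$, Burkholder's inequality gives
$$R\le C_p\sqrt n\,\max_{j<n}\|\Theta_j(D_{j\tau})\|_p+n\max_{j<n}\|\bar\Theta_j(D_{j\tau})\|_p,$$
where we may take $C_p\ge1$.

Since $B$ is independent of the homogeneous field $u$, both $\Theta_j$ and $\bar\Theta_j$ satisfy the hypotheses of Lemma 4.2. Moreover $\|\Theta_j(0)\|_p\le M\tau^\beta$, and $\|\bar\Theta_j(0)\|_p\le C\tau^\beta$ by Proposition 4.1.

Apply the lemma with $\theta=(4C_p\sqrt n)^{-1}$ in the first term and $\theta=(4n)^{-1}$ in the second. After absorbing $R/2$,
$$\|D_{n\tau}\|_p\le\big(Cn^{\frac12+\frac1{2p}}M+Cn^{1+\frac1p}\big)\tau^\beta .$$
Divide by $(n\tau)^\beta$ and take the supremum over $t$ and $\tau$. For a sufficiently large fixed $n$ this gives $M\le M/2+C$, with $C$ independent of $T$. ∎

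### 4.3. Dependence on the past

**Proposition 4.4.** *Let $u_0=0$ and $t,r>0$, and put $\bar u_r=\mathbb E[u(t)\mid\mathcal F_{t-r}]$. Then*
$$\bar u_r(x)=-\frac1r\,\mathbb E[Z_r(t,x)\mid\mathcal F_{t-r}].\tag{4.4}$$
*Consequently $\mathbb Eu(t)=0$ and*
$$\|\bar u_r\|_p\le Cr^{-\alpha},\qquad\partial_1\bar u_r\le\frac1r.\tag{4.5}$$
*Moreover, for $\psi\in C_c^\infty(\mathbb R^N)$ and $\varphi\in C_c^\infty((0,t)\times\mathbb R^N)$,*
$$\|\langle u(t)-\bar u_r,\psi\rangle\|_2^2\le Cr|\psi|_{L^2}^2,\tag{4.6}$$
$$\mathbb E[u(t,0)\,\xi(\varphi)]=\int_0^t\!\!\int\mathbb E\mathbf E\,\rho(X_q(t,0)-x)\,\varphi(t-q,x)\,dx\,dq.\tag{4.7}$$

*Proof.* Take $\gamma(s)=b(s-t+r)^+$. By (3.5), $g^\gamma(t,0)\le bZ_r$. Lemma 3.3 with $\kappa=0$ gives, almost surely for all rational $b$,
$$-\frac{b^2r}2-\int_{-br}^0\bar u_r(\lambda e_1)\,d\lambda\le b\,\mathbb E[Z_r\mid\mathcal F_{t-r}].$$
Divide by $b$ and let $b\to0$ from each side. This proves (4.4) at $x=0$, and hence at every $x$ by homogeneity.

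The first bound in (4.5) follows from Proposition 4.1. The second, understood in distributions, holds because $x_1+Z_r(t,x)$ increases with $x_1$. Letting $r\to\infty$ gives $\mathbb Eu(t)=0$.

Now let $F=\langle u(t),\psi\rangle$, and let $g_\varphi$ be the height associated with $\Psi_\varphi$. Then
$$F(\xi+\varphi)-F(\xi)=-\langle g_\varphi(t),\partial_1\psi\rangle .$$
Splitting $\partial_1\psi$ into its positive and negative parts writes this as a difference of concave functions of $\varphi$. By Lemma 3.2, $F$ has a gradient $k$ with
$$\langle k,\varphi\rangle=-\mathbf E\int_0^t\!\!\int\partial_1\psi(x)\,\Psi_\varphi(t-q,X_q(t,x))\,dx\,dq.\tag{4.8}$$
Integrating by parts and changing variables, we find
$$k(t-q,\cdot)=\check\rho*\mathbf E[\psi\circ X_q(t,\cdot)^{-1}],\qquad\check\rho(x)=\rho(-x).$$
By (3.2) with $f=1$,
$$\mathbb E|k(t-q,\cdot)|_{L^2}^2\le C\,\mathbb E\mathbf E\int\psi^2J_q\,dx=C|\psi|_{L^2}^2 .$$
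Lemma 3.4 now gives (4.6).

To obtain (4.7), take the expectation of (4.8) and use the second assertion of Lemma 3.4. By homogeneity we may replace $X_q(t,x)$ by $x+X_q(t,0)$. Integrate by parts in $x_1$ and let $\psi$ tend to a Dirac mass. ∎

## 5. Existence and uniqueness of stationary solutions

### 5.1. Strong convergence in the nondegenerate case

**Proposition 5.1.** *Let $T\ge1$ and $\varepsilon>0$. Let $u,v$ be solutions started, at possibly different times not later than $t-T$, from data satisfying (H). Then*
$$\|u(t)-v(t)\|_1\le CT^{-\alpha+\varepsilon}.$$

*Proof.* Put $\delta=T^{-\alpha+\varepsilon}$, and let $v^\delta$ be obtained from $v$ by adding the constant $\delta$ at time $t-T$. Then $v^\delta\ge v$, and $\mathbb E(v^\delta(t)-v(t))=\delta$ by Section 3.3. By symmetry it is enough to prove that $\mathbb Ew^+(t)\le C\delta$ for $w=u-v^\delta$.

Apply Lemma 3.1 on $[t-T,t]$, with $a=(u+v^\delta)/2$. On $\Sigma$ we have $v^\delta\le a\le u$ along $X^a$. Comparison of scalar ordinary differential equations gives
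$$D_T^u(t,x)\le D_T^a(t,x)\le D_T^{v^\delta}(t,x).$$

For $z\in\mathbb R^N$ put $z^*=z-B_T+\frac12\delta Te_1$, and define the event
$$A(z)=\{D_T^u(t,z^*)\le-\delta T/2\}\cup\{D_T^{v^\delta}(t,z^*)+\delta T\ge\delta T/2\}.$$
We claim that $\Sigma$ implies $A(z)$ at $z=X_T^a(t,x)$. The points $z^*$ and $x$ have the same transverse coordinates. If $z_1^*\le x_1$, monotonicity of the flow gives
$$X_T^{u,1}(t,z^*)\le X_T^{u,1}(t,x)\le z_1,$$
which is the first alternative. If $z_1^*>x_1$, it gives $X_T^{v^\delta,1}(t,z^*)\ge z_1$, which is the second.

For fixed $B$, the field $w^+(t-T,z)\mathbf 1_{A(z)}$ is homogeneous. By (3.3), (3.2) and Proposition 4.1,
$$\mathbb Ew^+(t)\le\mathbb E\mathbf E\big[w^+(t-T,0)\mathbf 1_{A(0)}\big]\le C\,(\mathbb P\otimes\mathbf P)(A(0))^{1/2}.$$
By (3.6), $D_T^{v^\delta}+\delta T$ has the law of $D_T^v$. Proposition 4.3 and Markov's inequality therefore bound the last probability by $C(T^\beta/\delta T)^p=CT^{-\varepsilon p}$. It remains to take $p$ large. ∎

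### 5.2. The degenerate case and general data

*Proof of Theorem 2.3.* The Galilean transformation with $\gamma(s)=cs$ reduces the theorem to $c=0$. The constants in Propositions 4.1 and 5.1 do not depend on $\nu$. By Proposition 2.1(ii) and Fatou's lemma, the moment bound on $u$ and Proposition 5.1 also hold for $\nu=0$.

(i) Proposition 5.1 shows that $S_{t-T,t}0$ is Cauchy in $\|\cdot\|_1$, with the rate (2.4). The moment bounds give convergence in every $\|\cdot\|_p$. The limit $U(t)$ is centered, and it is a fixed function of the noise before $t$, shifted by $t$. By (2.3), $S_{s,t}U(s)=U(t)$. Hence $U$ is an adapted stationary solution.

(ii) Let $A_\ell$ denote the average in (2.5), and let $\delta>0$. By truncating and convolving $u_0$, choose a smooth datum $v_0$ with $\|u_0-v_0\|_1\le\delta$. Choose $\ell$ with $\|A_\ell u_0\|_1\le\delta$.

The datum $u_0'=v_0-A_\ell v_0$ is within $3\delta$ of $u_0$. It is bounded, and its integrals along $e_1$ are bounded by $\ell|v_0|_{L^\infty}$. Thus it satisfies (H). Proposition 5.1 gives $\|S_{0,t}u_0'-U(t)\|_1\to0$, and so by (2.3)
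$$\limsup_{t\to\infty}\|S_{0,t}u_0-U(t)\|_1\le3\delta .$$
This proves the convergence. If the law of $u_0$ is invariant, it must therefore equal the law of $U(0)$. Finally, $U(0)$ satisfies (2.5), because white noise is ergodic under translations in $x_1$. ∎

## 6. Identification of the exponents

*Proof of Theorem 2.4.* By a diagonal argument, choose $t_n\to\infty$ and viscosities $\nu_n>0$ such that the corresponding fields $u_n=S_{-t_n,0}0$ converge to $U(0)$ in every $\|\cdot\|_p$. If $\nu>0$, simply take $\nu_n=\nu$. Estimates (4.5) and (4.6) then pass to $U$.

*Step 1: upper bounds for the response.* Define $\Gamma_n$ from $u_n(0)$ as in Definition 2.2. By (4.7), for $r<t_n$ the function $\Gamma_n(r,\cdot)/m$ is the density of
$$B_r+D_re_1-\eta,$$
where $\eta$ is an independent variable with density $\rho/m$.

Projection on the first Wiener chaos is a contraction, so $\Gamma_n\to\Gamma$ in $L^2$. Along a subsequence, $\Gamma_n(r,\cdot)\to\Gamma(r,\cdot)$ in $L^2$ for almost every $r$. By Proposition 4.3, the moments of $\Gamma_n(r,\cdot)$ of every order are bounded uniformly in $n$, so they converge.

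It follows that $\Gamma(r,\cdot)$ is nonnegative with integral $m$. For almost every $r\ge1$,
$$\int|x_1|^p\,\Gamma\,dx\le Cr^{p\beta},\qquad\int|y|^p\,\Gamma\,dx\asymp r^{p/2}.\tag{6.1}$$
This step is valid in every dimension, which gives the bound in Remark 2.5.

*Step 2: proof of* (ii). By (6.1), half the mass of $\Gamma(r,\cdot)$ lies in a box of volume $Cr^{\beta+(N-1)/2}=Cr^{1+2\alpha}$. The Cauchy–Schwarz inequality gives $|\Gamma(r,\cdot)|_{L^2}^2\ge r^{-1-2\alpha}/C$. Therefore
$$\big\|\mathbb E[U(0)\mid\mathcal F_{-T}]\big\|_2^2\ge\int_T^\infty|\Gamma(r,\cdot)|_{L^2}^2\,dr\ge T^{-2\alpha}/C.\tag{6.2}$$
The upper bounds are given by (4.5). The inequality $\|Y\|_2\le\|Y\|_1^{1/3}\|Y\|_4^{2/3}$ extends the lower bound to $p=1$, and hence to all $p$.

The field $S_{-T,0}0$ is centered and independent of $\mathcal F_{-T}$. Thus
$$\|S_{-T,0}0-U(0)\|_1\ge\big\|\mathbb E[U(0)\mid\mathcal F_{-T}]\big\|_1\ge T^{-\alpha}/C .$$

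*Step 3: proof of* (i). The second moment of $B_r^1+D_r-\eta_1$ is at least the variance of its conditional mean given $\mathcal F_{-r}$. By (4.4),
$$\frac1m\int x_1^2\,\Gamma_n(r,x)\,dx\ge r^2\big\|\mathbb E[u_n\mid\mathcal F_{-r}]\big\|_2^2 .$$
Let $n\to\infty$ and use (6.2). This gives the lower bound $r^{2\beta}/C$ for $p=2$. Interpolation with (6.1), as in Step 2, gives it for all $p$.

*Step 4: proof of* (iii). Apply (4.5) and (4.6) with $r=T$ to the rescaled test function. We obtain
$$\|\langle U_T,\psi\rangle\|_2\le C\big(|\psi|_{L^1}+|\psi|_{L^2}\big).\tag{6.3}$$

For the lower bound, let $\varepsilon\in(0,1)$ and $T\ge1/\varepsilon$. Put
$$G_T=\xi_T\big(\mathbf 1_{(-2\varepsilon,-\varepsilon)}\otimes\psi\big),\qquad x_T=(T^{-\beta}x_1,T^{-1/2}y).$$
The definition of $\Gamma$ and homogeneity give
$$\mathbb E\big[\langle U_T,\psi\rangle G_T\big]=\frac1T\int_{\varepsilon T}^{2\varepsilon T}\!\!\int\Gamma(r,x)\,\langle\psi,\psi(\cdot+x_T)\rangle\,dx\,dr .$$
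In this range of $r$, (6.1) gives $\int|x_T|\,\Gamma(r,x)\,dx\le C\sqrt\varepsilon$. We can therefore fix $\varepsilon$ so small that
$$\mathbb E\big[\langle U_T,\psi\rangle G_T\big]\ge\tfrac12\varepsilon m|\psi|_{L^2}^2\qquad\text{for all }T\ge1/\varepsilon.\tag{6.4}$$
Since $G_T$ has variance $\varepsilon|\psi|_{L^2}^2$, the lower bound follows from the Cauchy–Schwarz inequality.

*Step 5: proof of* (iv). Estimate (6.3), applied to localized Fourier modes, bounds $U_T$ in $L^2(\Omega;H^{-s}_{\rm loc})$ for every $s>N/2$. The law of $\xi_T$ does not depend on $T$. This proves tightness.

Take $\psi=\partial_1\phi$ with $\phi\in C_c^\infty$, $\phi\ge0$ and $\phi\ne0$. Let $\varepsilon$ and $G_T$ be as in Step 4, and put $A_T=\langle U_T,\psi\rangle$. The variable $G_T$ is $\mathcal F_{-\varepsilon T}$-measurable. Since $\alpha+\beta=1$, the second inequality in (4.5) gives
$$\mathbb E[A_T\mid\mathcal F_{-\varepsilon T}]\ge-\frac1\varepsilon\int\phi .$$

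Let $(A,G)$ be a limit in law of $(A_T,G_T)$. Multiply the last inequality by a bounded continuous nonnegative function of $G_T$ and take expectations. By (6.3), $A_T$ and $A_TG_T$ are uniformly integrable. We may thus pass to the limit here and in (6.4), which gives
$$\mathbb E[A\mid G]\ge-\frac1\varepsilon\int\phi,\qquad\mathbb E[AG]>0 .$$
If $(A,G)$ were Gaussian, $\mathbb E[A\mid G]$ would be a nonconstant affine function of the nondegenerate Gaussian variable $G$. It would then be unbounded below, a contradiction. ∎

## Appendix: Solutions on the whole space

*Proof of Proposition 2.1.* We use periodic approximations, as is done on the line in [12]. Take $s=0$ and fix $T$. Constants may now depend on $T$ and on the bounds for $u_0$. Dependence on $\nu$ is indicated.

Let $\chi\in C_c^\infty((-\frac12,\frac12)^N)$ be nonnegative and equal to $1$ on $[-\frac14,\frac14]^N$. For dyadic $L$, let $u_L$ solve (1.1) on the torus of side $L$, with noise $W_L=\chi(\cdot/L)W$ and datum $\chi(\cdot/L)u_0$.

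For $\nu>0$, the function $v=u_L-W_L$ solves, path by path, the uniformly parabolic semilinear equation
$$\partial_tv+u_L\partial_1v-\mathcal Lv=-(v+W_L)\partial_1W_L+\mathcal LW_L .$$
The maximum principle gives global existence and
$$|u_L|\le\Lambda_L:=Ce^{C\omega_L},\qquad\omega_L=\sup_{t\le T,\ |x|_\infty\le L}\ \sum_{|j|\le2}|\partial^jW| .$$
By (2.1), $\Lambda_L=L^{o(1)}$. Duhamel's formula on time intervals of length $(C_\nu\Lambda_L)^{-2}$ gives $|\nabla u_L|\le C_\nu\Lambda_L^C$. By induction, it bounds each higher derivative by a polynomial in $\Lambda_L$ and in the norms of derivatives of $W_L$. All these bounds are $L^{o(1)}$.

On the cube $|x|_\infty<L/4$, the difference $w=u_{2L}-u_L$ vanishes initially and satisfies
$$\partial_t|w|+\partial_1(a|w|)\le\mathcal L|w|,\qquad|a|\le\Lambda_{2L}.$$
Test this inequality with $\theta=\chi(2x/L)e^{-\langle x\rangle}$. The first and second derivatives of $\theta$ are bounded by $C\theta+Ce^{-L/8}$. Gronwall's lemma gives
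$$\int|w(t)|\,\theta\,dx\le Ce^{C\Lambda_{2L}}L^Ne^{-L/8}.$$

Let $L_0$ be the smallest dyadic number, above a sufficiently large constant, such that $\Lambda_{2L}\le L^{1/4}$ for all dyadic $L\ge L_0$. It does not depend on $\nu$, and
$$\sup_{t\le T}\int_{|x|\le L/32}|u_{2L}-u_L|\,dx\le e^{-L/16},\qquad L\ge L_0.\tag{A.1}$$

Interpolating (A.1) with the derivative bounds shows that $u_{2L}-u_L$ and each of its derivatives are exponentially small on $|x|\le L/64$. Thus $u_L$ converges to a tame solution $u$, which is unique by Lemma 3.1. Comparing $u$ with $u_L$ for $L$ of order $\max(L_0,|x|,C_\nu)$ gives $K\le C_\nu L_0$.

For the random noise, $\omega_L$ is at most the maximum of $CL^N$ variables with the law of $\omega_1$, which has Gaussian tails. Hence
$$\mathbb P(\Lambda_{2L}>L^{1/4})\le CL^Ne^{-(\log L)^2/C},$$
and $L_0$ has moments of all orders. This proves (i). The same Gaussian bound, applied to each derivative, proves (2.1) by the Borel–Cantelli lemma.

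For (ii), estimate (A.1) gives, for large $L$,
$$\sup_{\nu\in(0,1]}\ \sup_{t\le T}\ \mathbb E\int_{[0,1]^N}|u-u_L|\,dx\le Ce^{-L/16}+C\,\mathbb E[L_0\mathbf 1_{L_0>L}].$$
The right side tends to zero as $L\to\infty$.

For fixed $L$, the hypotheses of [6] hold with flux $\frac12u^2e_1$, diffusion matrix $\operatorname{diag}(0,1,\dots,1)$ and noise coefficients $\chi(\cdot/L)(\rho*f_k)$, where $(f_k)$ is an orthonormal basis of $L^2(\mathbb R^N)$. By Theorems 6.2 and 6.4 of [6], the solutions with the additional term $\nu\Delta$ converge, as $\nu\to0$, to the unique kinetic solution. The estimate in the proof of Theorem 6.2 there holds in $L^1$ of probability and space, uniformly in $t\le T$. The limits $\nu\to0$ and $L\to\infty$ therefore exist and can be interchanged. ∎
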